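\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\HH}{\mathcal H}
\newcommand{\XX}{\mathcal X}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\type}{\operatorname{type}}
\newcommand{\pol}{\operatorname{pol}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\hyp}[1]{\textup{($\mathfrak A#1$)}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bf The exact reachable set of a rotating linear molecule\\
driven by smooth electric fields}
\author{Claude}
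\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which rotational states of a polar linear molecule can be
reached exactly, in finite time, by smooth electric pulses of amplitude less
than a given $\delta>0$. Starting from an eigenstate, they are the unit
vectors whose spherical harmonic components satisfy
$\limsup_\ell((2\ell)!\,\|\psi_\ell\|)^{1/\ell}<\delta/2$. On this set the
system is exactly simultaneously controllable. The result follows from a
criterion for exact controllability, which we verify in explicit coordinates
adapted to the field.
\end{abstract}

\section{Introduction}

A polar molecule rotating in the gas phase can be oriented by electric
fields, and designing such fields is a standard task of quantum control (see
the survey \cite{KLS}). The basic model is the rigid linear molecule.
Boscain, Caponigro and Sigalotti \cite{BCS12} proved that three orthogonal
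fields of arbitrarily small amplitude steer it arbitrarily close to any state.
They also observed that exact descriptions of reachable sets were known only
for equations in one space dimension.

In this paper we give such a description for the linear molecule driven by
smooth pulses. It holds for every bound on the field, and it gives a formula
for the amplitude needed to reach a given state exactly.

\subsection{The model}

The wavefunction lies in the unit sphere $\mathcal S$ of
$\HH=L^2(\mathbb S^2,\CC)$ and solves
\begin{equation}\label{eq:main}
i\,\partial_t\psi=-\Delta\psi+(u(t)\cdot x)\,\psi,
\qquad x\in\mathbb S^2\subset\RR^3 .
\end{equation}
Here $\Delta$ is the Laplace--Beltrami operator, $u(t)\in\RR^3$ is the
electric field, and $\mathbb S^2$ has total measure one. The eigenvalues of
$-\Delta$ are $\lambda_\ell=\ell(\ell+1)$, $\ell\ge0$. The eigenspace
$\HH_\ell$ consists of the spherical harmonics of degree $\ell$ and has
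dimension $2\ell+1$. We write $\psi_\ell$ for the component of $\psi$ in
$\HH_\ell$.

\subsection{The main results}

Define the \emph{type} of $\psi\in\HH$ by
\[
\type(\psi)=2\limsup_{\ell\to\infty}
\big((2\ell)!\,\|\psi_\ell\|\big)^{1/\ell}\in[0,\infty].
\]
Finite sums of spherical harmonics have type zero.

\begin{theorem}\label{thm:reach}
Let $\delta>0$ and $\psi^0,\psi^1\in\mathcal S$, with $\type(\psi^0)<\delta$.
The following are equivalent.
\begin{itemize}
\item[(i)] There exist $T>0$ and $u\in C_c^\infty((0,T),\RR^3)$ with
$\max|u|<\delta$ such that the solution of \eqref{eq:main} with
$\psi(0)=\psi^0$ satisfies $\psi(T)=\psi^1$.
\item[(ii)] $\type(\psi^1)<\delta$.
\end{itemize}
\end{theorem}

The implication from (ii) to (i) holds for any finite number of states at
once.

\begin{theorem}\label{thm:sim}
Let $\delta>0$, and let $(\psi^{0,\mu})_{\mu=1}^r$ and
$(\psi^{1,\mu})_{\mu=1}^r$ be two orthonormal families of states of type less
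than $\delta$. There exist $T>0$ and $u\in C_c^\infty((0,T),\RR^3)$ with
$\max|u|<\delta$ which steers $\psi^{0,\mu}$ exactly to $\psi^{1,\mu}$ for
every $\mu$.
\end{theorem}

\begin{corollary}\label{cor}
Let $\psi^0,\psi^1\in\mathcal S$, with $\type(\psi^0)=0$.
\begin{itemize}
\item[(a)] The infimum of $\max|u|$ over the smooth compactly supported
controls steering $\psi^0$ exactly to $\psi^1$ equals $\type(\psi^1)$.
\item[(b)] Some piecewise $C^2$ control steers $\psi^0$ exactly to $\psi^1$
if and only if $\type(\psi^1)<\infty$.
\end{itemize}
\end{corollary}

States of type zero are dense, so Theorem~\ref{thm:sim} contains approximate
simultaneous controllability by arbitrarily small fields. Our fields change
sign, whereas those of \cite{BCS12} have nonnegative components. We do not
determine the reachable set under that constraint, nor for controls that are
merely bounded, and we do not estimate $T$. For the closed constraint
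$|u|\le\delta$ and a target of type exactly $\delta$ we obtain only a
sufficient condition (Theorem~\ref{thm:crit}).

The proof faces two difficulties. First, low levels are coupled to level
$\ell$ only through factorially small amplitudes, while $2\ell+1$ components
must be prescribed with three controls. We find coordinates in which this
factorial decay is explicit. In these coordinates, a field whose direction
moves slowly along a suitable curve controls all of $\HH_\ell$ to first
order. Second, the correction of one level disturbs all the others. We
estimate this disturbance by combining invariance under time translations
with holomorphic dependence on the control.

Section~\ref{sec:frame} introduces the function spaces and reviews earlier
work. Section~\ref{sec:crit} proves a sufficient condition for exact
controllability. Section~\ref{sec:mol} verifies this condition for
\eqref{eq:main} and proves that the bound on the type is necessary.

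\section{Framework}\label{sec:frame}

Fix $\delta>0$, write $u=\delta n$, and put $\br\ell=1+|\ell|$. We equip
$\HH_\ell$ with the Hilbert norm
\[
\|h\|_*=\|h\|\prod_{j=1}^{\ell}\frac{\sqrt{4j^2-1}}{j}\asymp 2^\ell\|h\| .
\]
The same symbol denotes the induced norms on $\HH_\ell^r$ and on operators
$\HH_k\to\HH_\ell$.

\begin{definition}
For $s\in\RR$, $\XX_s$ is the space of sequences $c=(c_\ell)_{\ell\ge0}$,
$c_\ell\in\HH_\ell$, such that $\br\ell^s\|c_\ell\|_*\to0$. Its norm is
$\sup_\ell\br\ell^s\|c_\ell\|_*$. We set $\XX_\infty=\bigcap_s\XX_s$. A state
$\psi$ is regarded as an element of these spaces through the sequence
\[
[\psi]_\ell=(2\ell+1)!\,\delta^{-\ell}\psi_\ell .
\]
\end{definition}

Thus
\begin{equation}\label{eq:typeX}
\type(\psi)<\delta\ \Longrightarrow\ \psi\in\XX_\infty,
\qquad
\psi\in\XX_0\ \Longrightarrow\ \type(\psi)\le\delta .
\end{equation}

\begin{definition}
A \emph{pulse} of duration $T\in\pi\NN$ is a $C^5$ map $n:\RR\to\RR^3$ with
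support in $(0,T)$. A \emph{complex pulse} may take values in $\CC^3$. We
denote by $\Upsilon^n$ the propagator of \eqref{eq:main} from $0$ to $T$ for
$u=\delta n$. A \emph{frame} is an orthonormal $r$-tuple of states, also
viewed as an isometry $\CC^r\to\HH$.
\end{definition}

The Dyson series defines $\Upsilon^n$ for complex pulses and shows that it is
an entire function of $n$. The restriction $T\in\pi\NN$ is convenient because
$e^{i\pi\Delta}=I$.

\subsection{Review of earlier results}

By a theorem of Ball, Marsden and Slemrod \cite{BMS}, system \eqref{eq:main}
is not exactly controllable on $\mathcal S\cap H^s$ for any $s\ge0$. After
\cite{BCS12}, approximate simultaneous controllability in every $H^s$ was
proved in \cite{BCS14}. Under the Lie--Galerkin condition of that paper,
Caponigro and Sigalotti \cite{CS} showed that finitely many coordinates of
the final state can be prescribed exactly. These are the results closest to
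ours. With large fields, approximate controllability of \eqref{eq:main} holds
in small time up to a global phase \cite{Parada}, building on \cite{CP,BP}.
In the opposite direction, bounds of the form $(C\|u\|_{L^1})^\ell/\ell!$ for
the high components of tri-diagonal systems were obtained in \cite{BCC}.

Exact controllability is known for several one-dimensional equations whose
coupling coefficients decay polynomially \cite{Be,BL,MN,Ne}. That hypothesis
fails for \eqref{eq:main}, where only neighbouring levels are coupled.

Several of our tools are classical. Linearizing along a suitably chosen
nontrivial control is the idea of Coron's return method \cite{Coron}.
Replacing a Nash--Moser iteration by a fixed point with a smoother remainder
goes back to H\"ormander \cite{Hormander}. Low levels are handled by periodic
controls as in \cite{Chambrion} and by a topological argument as in
\cite{CS}. We use the realization of spherical harmonics on a complex cone
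\cite{BT}, a change of variables modelled on Neumann series of Bessel
functions \cite{Watson}, and the iterated adiabatic conjugation for spectra
with growing gaps \cite{Howland,Nenciu}.

\subsection{Notation}

The dot product on $\CC^3$ is bilinear, and $|v|_*=|\Re v|+|\Im v|$. For a
complex pulse we put $\rho(n)=\max\{1,\max_t|n(t)|_*\}$. The orthogonal
projection onto $\bigoplus_{\ell<L}\HH_\ell$ is $P_L$. If $q:\CC^r\to\HH$ is
injective, $\pol(q)=q(q^*q)^{-1/2}$ is the associated frame.

Throughout, $\eps\in(0,1/100)$ is a small absolute constant. The symbol
$\ell^{a+}$ stands for $\br\ell^{a+C\eps}$, with $C$ a numerical constant.
Finitely many such constants occur, and $\eps$ is fixed so that $C\eps<1/100$
for all of them. Constants implied by $\lesssim$ and $O(\cdot)$ never depend
on the level indices. They may depend on $\delta$, $\eps$, the duration, the
initial frame, and the stated bounds on the controls.

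\section{A criterion for exact controllability}\label{sec:crit}

Fix a frame $\Phi=(\phi^1,\dots,\phi^r)$ of real spherical harmonics, with
$-\Delta\phi^\mu=\lambda^{(\mu)}\phi^\mu$, and set
\[
F_\ell(n)=\big([\Upsilon^n\phi^\mu]_\ell\big)_{\mu=1}^r\in\HH_\ell^r .
\]
We shall perturb a pulse $\gamma$ of duration $T$ without changing its
modulus. For a $T$-periodic map $\theta:\RR\to\RR^3$ let
\[
n_\theta(t)=\exp(\theta(t)\times)\,\gamma(t),
\qquad G_\ell(\theta)=F_\ell(n_\theta).
\]
Let $E_\ell\subset L^2((0,T),\CC^3)$ be spanned by the functions
$e^{-i\omega t}v$ with $v\in\CC^3$, $\omega\in\frac{2\pi}{T}\ZZ$ and
$|\omega-\lambda_\ell|\le\ell/2$. Let $A_\ell(\theta):E_\ell\to\HH_\ell^r$ be
the restriction of the complex-linear differential $dG_\ell(\theta)$.
Consider the following properties.

\begin{description}
\item[\hyp1] $\|F_\ell(n)\|_*\lesssim\rho(n)^\ell$, uniformly over complex
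pulses of a given duration which lie in a bounded subset of $C^5$ and satisfy
$|\dot n|_*\le\eps$.

\item[\hyp2] Let $s\in\RR$, $\eta>0$ and $L\ge2$. Let
$U:\mathcal Q\to SU(P_L\HH)$ be continuous on a finite-dimensional compact
convex set, and extend $U(q)$ by the identity on the higher levels. Then there
are smooth pulses $\tilde n_q$ of a common duration, continuous in $q$ and
with $\|\tilde n_q\|_{C^1}\le\eta$, such that $(\Upsilon^{\tilde n_q})^{\pm1}$
preserve $\XX_\infty$ and are $\eta$-close to $U(q)^{\pm1}$ in the operator
norm of $\XX_s$.

\item[\hyp3] There are a smooth pulse $\gamma$, with $|\gamma|\le1$ and
$|\dot\gamma|\le\eps/4$, and $\eta_0,\ell_0>0$ such that $A_\ell(\theta)$ has
a right inverse of norm at most $1$ whenever $\|\theta\|_{C^5}\le\eta_0$ and
$\ell\ge\ell_0$.
\end{description}

\begin{theorem}[Exact controllability criterion]\label{thm:crit}
Assume \hyp1--\hyp3. For every frame $\Psi^1$ of $r$ states in $\XX_\infty$
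there is a smooth pulse $n$ with $|n|\le1$ and $\Upsilon^n\Phi=\Psi^1$.
\end{theorem}

We decrease $\eta_0$ so that $|\dot n_\theta|\le\eps/2$ whenever
$\|\theta\|_{C^5}\le2\eta_0$.

\subsection{Preliminaries}

Apply Cauchy's inequalities to \hyp1 on a ball of $C^5$ whose radius is a
small multiple of $1/\ell$. For complex pulses in a bounded subset of $C^5$
with $|\dot n|_*\le3\eps/4$, this gives
\begin{equation}\label{eq:cauchy}
\|d^jF_\ell(n)\|\lesssim\ell^j\rho(n)^\ell,\qquad j=0,1,2,\quad\ell\ge1,
\end{equation}
where the differentials act on $C^5$. Moreover, for small real $\tau$,
\begin{equation}\label{eq:transl}
F^\mu_\ell(n(\cdot-\tau))=e^{i(\lambda_\ell-\lambda^{(\mu)})\tau}F^\mu_\ell(n).
\end{equation}
The next lemma turns these two facts into decay estimates.

\begin{lemma}\label{lem:freq}
Let $g$ be an entire function with values in a Banach space,
$\sigma\in\RR\setminus\{0\}$, $N\ge1$ an integer, and $\tau_0=\pi N/|\sigma|$.
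If $\|g(\tau)-e^{i\sigma\tau}y\|\le\eta$ for $0\le\tau\le\tau_0$, then
\[
\|y\|\le\eta+2^{-N}\max_{|\tau|\le2\tau_0}\|g(\tau)\| .
\]
\end{lemma}

\begin{proof}
Take the $N$th forward difference at $0$ with step $\tau_0/N$. For
$e^{i\sigma\tau}y$ it equals $(-2)^Ny$. For $g-e^{i\sigma\tau}y$ its norm is
at most $2^N\eta$. For $g$ its norm is at most
$(\tau_0/N)^N\max_{[0,\tau_0]}\|g^{(N)}\|$, which by Cauchy's inequality does
not exceed $\max_{|\tau|\le2\tau_0}\|g\|$.
\end{proof}

Complex translates of a pulse are not defined. We use instead the Taylor
polynomials
\[
n^\tau=\sum_{j<m}\frac{(-\tau)^j}{j!}\,\partial_t^jn,\qquad\tau\in\CC .
\]
For real $\tau$ they satisfy
$\|n^\tau-n(\cdot-\tau)\|_{C^5}\lesssim|\tau|^m\|n\|_{C^{m+5}}$.

\subsection{First step: separation of the levels}

\begin{lemma}\label{lem:sep}
Let $s\ge100$ and $C_0>0$. Let $\theta=\sum_{j\ge1}(\theta_j+\bar\theta_j)$,
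with $\theta_j\in E_j$, $\|\theta_j\|\le C_0j^{-s}$ and
$\|\theta\|_{C^5}\le\eta_0$. Then, for large $\ell$,
\[
\|G_\ell(\theta)-A_\ell(\theta)\theta_\ell\|_*\lesssim\ell^{-s-1}.
\]
For given $s$ and $C_0$, the constant and the threshold on $\ell$ are uniform
in $\theta$.
\end{lemma}

\begin{proof}
The moduli of the Fourier coefficients of $\theta_j$ have sum $O(j^{1-s})$,
so $\|\theta_j\|_{C^k}\lesssim j^{2k+1-s}$. Split $\theta=\theta'+\theta''$,
where $\theta'$ collects the terms with $j\le J=\ell^{3/4}$. Then
$\|\theta''\|_{C^5}\lesssim J^{12-s}$. For real $\theta$ we have
$\rho(n_\theta)=1$. Hence Taylor's formula at $\theta$ and \eqref{eq:cauchy}
give
\[
G_\ell(\theta)=G_\ell(\theta')+dG_\ell(\theta)\theta''+O(\ell^2J^{24-2s}),
\]
and the last term is $O(\ell^{-s-1})$. We treat the other two terms, one
component $\mu$ at a time, by Lemma~\ref{lem:freq} with
$N=\lceil\log^2\ell\rceil$.

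Let first $n=n_{\theta'}$. The map $\theta'$ is bounded in $C^6$ and has
frequencies $O(\ell^{3/2})$. Therefore
$\|n\|_{C^{5+j}}\lesssim_j\ell^{3(j-1)/2}$ for every $j\ge1$. Take
$g(\tau)=F^\mu_\ell(n^\tau)$, with any fixed $m$, and
$\sigma=\lambda_\ell-\lambda^{(\mu)}$, so that
$\tau_0\lesssim\ell^{-2}\log^2\ell$. For $|\tau|\le2\tau_0$ we have
$\|n^\tau-n\|_{C^5}\lesssim\tau_0$, so $g$ is bounded there. By
\eqref{eq:cauchy} and \eqref{eq:transl}, the lemma applies to
$y=F^\mu_\ell(n)$ with $\eta\lesssim\ell(\tau_0\ell^{3/2})^m$. Since $m$ is
arbitrary, $G_\ell(\theta')=O(\ell^{-\infty})$.

Now let $n=n_\theta$ and $m=\lfloor(s-13)/2\rfloor$, so that $\theta$ is
bounded in $C^{m+5}$. Every Fourier mode $e^{-i\omega t}v$ of
$\theta''-\theta_\ell$ satisfies $|\omega-\lambda_\ell|\ge\ell$. For $|v|=1$,
the corresponding variation of $n$ is $e^{-i\omega t}p(t)$, where $p$ is
bounded in $C^{m+5}$ and supported in the support of $\gamma$. Take
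\[
g(\tau)=dF^\mu_\ell(n^\tau)[e^{-i\omega t}p^\tau],\qquad y=g(0),\qquad
\sigma=\lambda_\ell-\lambda^{(\mu)}-\omega .
\]
For large $\ell$ we have $|\sigma|\ge\ell/2$ and $\tau_0\le2\pi N/\ell$. If
$|\tau|\le2\tau_0$, then $\rho(n^\tau)\le1+\eps|\tau|$, so
\[
\|g(\tau)\|_*\lesssim\br\omega^5\ell\,e^{4\pi\eps N}
\le\br\omega^5\ell\,(4/3)^N .
\]
By \eqref{eq:cauchy} and the derivative of \eqref{eq:transl} with respect to
$n$, we may take $\eta\lesssim\br\omega^5\ell^2\tau_0^m$. Thus
$\|y\|_*\lesssim\br\omega^5\ell^{3-m}$. Summing over the modes gives
\[
\|dG_\ell(\theta)(\theta''-\theta_\ell)\|_*
\lesssim J^{12-s}\ell^{3-m}\le\ell^{20-5s/4}\le\ell^{-s-1}. \qedhere
\]
\end{proof}

\subsection{Second step: a fixed point}

We look for a pulse $n_\theta$, which adjusts the high levels, followed by a
pulse given by \hyp2, which adjusts the low ones. Put $s=100$ and
$\Psi(\theta)=\Upsilon^{n_\theta}\Phi$. The set
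\[
\mathcal Z=\Big\{\sum_{j\ge L}(\theta_j+\bar\theta_j):\
\theta_j\in E_j,\ \|\theta_j\|\le j^{-s}\Big\}
\]
is convex and compact in $C^5$, and its topology is that of convergence of
each $\theta_j$. It shrinks to $\{0\}$ as $L\to\infty$. Take $L\ge\ell_0$ so
large that $L^2>r$, that $P_L\Psi^1$ is injective, and that
$\|\theta\|_{C^5}\le\eta_0$ and $\|P_L\Psi(\theta)-\Psi(0)\|\le1/16$ on
$\mathcal Z$. Let
\[
\mathcal Q=\{q:\CC^r\to P_L\HH\ \text{linear}:\ \|q-P_L\Psi(0)\|\le1/4\}.
\]
Every $q\in\mathcal Q$ is injective. The group $SU(P_L\HH)$ is a fibre bundle
over the frames of $P_L\HH$, and $\mathcal Q$ is contractible. Hence there is
a continuous $U:\mathcal Q\to SU(P_L\HH)$ with $U(q)\pol(q)=\pol(P_L\Psi^1)$.

Apply \hyp2 in $\XX_{s+1}$ and set
\[
Y(q)=(\Upsilon^{\tilde n_q})^{-1}\Psi^1,\qquad
\tilde Y(q)=\pol(P_LY(q))\,(q^*q)^{1/2}.
\]
If $Y(q)$ were $U(q)^{-1}\Psi^1$, we would have $\tilde Y(q)=q$, and $Y(q)$
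would agree with $\Psi^1$ on the levels $\ell\ge L$. So, for $\eta$ small
enough depending on $L$,
\[
\|\tilde Y(q)-q\|\le1/8,\qquad
\|[Y(q)]_\ell\|_*\le C\ell^{-s-1}\quad(\ell\ge L),
\]
with $C$ independent of $L$.

Let $A_\ell^+=A_\ell^*(A_\ell A_\ell^*)^{-1}$. This right inverse is
continuous in $\theta$ and has norm at most $1$. Define
$(\theta,q)\mapsto(\hat\theta,\hat q)$ by
\begin{align}
\hat\theta_\ell&=A_\ell^+(\theta)\big([Y(q)]_\ell-G_\ell(\theta)
+A_\ell(\theta)\theta_\ell\big),\qquad\ell\ge L,\label{eq:fp}\\
\hat q&=P_L\Psi(\theta)+q-\tilde Y(q).\notag
\end{align}
By Lemma~\ref{lem:sep}, $\|\hat\theta_\ell\|\le C'\ell^{-s-1}$ with $C'$
independent of $L$. For $L$ large we thus have a continuous map of
$\mathcal Z\times\mathcal Q$ into itself. By Schauder's theorem it has a
fixed point $(\theta,q)$.

Applying $A_\ell(\theta)$ to \eqref{eq:fp} shows that $\Psi(\theta)$ and
$Y(q)$ agree on all levels $\ell\ge L$. Both are frames, so $P_L\Psi(\theta)$
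and $P_LY(q)$ have the same Gram matrix. The equation $\hat q=q$ gives
$\pol(P_L\Psi(\theta))=\pol(P_LY(q))$. Hence $\Psi(\theta)=Y(q)$, that is,
\[
\Upsilon^{\tilde n_q}\Upsilon^{n_\theta}\Phi=\Psi^1 .
\]

\subsection{Third step: smoothness of the control}

The states of $Y(q)$ belong to $\XX_\infty$. If
$\|\theta_\ell\|=O(\ell^{-s})$ for some $s\ge100$, then \eqref{eq:fp} and
Lemma~\ref{lem:sep} give $\|\theta_\ell\|=O(\ell^{-s-1})$. By induction,
$\theta$ is smooth. The concatenation of $n_\theta$ and $\tilde n_q$ proves
Theorem~\ref{thm:crit}. \qed

\section{The 3D molecule}\label{sec:mol}

We now prove \hyp1--\hyp3. The necessity of the bound on the type comes from
the same computations.

\subsection{Matrix representations}

Identify $\HH_\ell$ with the harmonic homogeneous polynomials of degree
$\ell$. We evaluate them on the cone $\{\xi\in\CC^3:\xi\cdot\xi=0\}$, and in
particular on
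\[
\Omega=\{e+ie':\ e,e'\in\RR^3\text{ orthonormal}\}\simeq SO(3),
\]
which carries its invariant probability measure. Since $\HH_\ell$ is
irreducible under rotations, an element of $\HH_\ell$ is determined by its
values on $\Omega$.

For $n\in\CC^3$ and $h\in\HH_\ell$ write
$(n\cdot x)h=fh+(x\cdot x)Dh$, with $fh\in\HH_{\ell+1}$ and
$Dh\in\HH_{\ell-1}$. On the cone, $f$ is multiplication by $n\cdot\xi$, and we
use the same letter for this function. Let $M=-i\,n\cdot(x\times\nabla)$. For
$n=(0,0,1)$ the classical formulas are
\[
fY_\ell^m=\sqrt{\frac{(\ell+1)^2-m^2}{(2\ell+1)(2\ell+3)}}\;Y_{\ell+1}^m,
\qquad D=f^*,\qquad MY_\ell^m=mY_\ell^m .
\]
By rotation invariance and polynomial dependence on $n$, the operator $M$
commutes with $f$ for every $n\in\CC^3$, and on $\HH_\ell$
\begin{equation}\label{eq:Theta}
Df=\Theta(\ell),\quad fD=\Theta(\ell-1),\qquad\text{where}\quad
\Theta(z)=\frac{n\cdot n}{4}+\frac{n\cdot n/4-M^2}{(2z+1)(2z+3)} .
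\end{equation}
We also get $\|f\|_*\le|n|_*$, $\|D\|_*\le|n|_*$ and $\|M\|_*\le\ell|n|_*$ on
$\HH_\ell$.

For real $n$ and $\xi\in\Omega$,
\begin{equation}\label{eq:modf}
|n\cdot\xi|^2=|n|^2-(n\cdot\hat\xi)^2,\qquad\hat\xi=\Re\xi\times\Im\xi .
\end{equation}
By Schur's lemma, $\|\cdot\|_*$ is proportional to the norm of $L^2(\Omega)$
on $\HH_\ell$. We find the factor by testing on $(n\cdot\xi)^\ell$ with $n$ a
real unit vector, for which $\|\cdot\|_*=1$. Together with the Schur
orthogonality relations this gives, for $h\in\HH_\ell$ and $\xi_0\in\Omega$,
\begin{gather}
\|h\|_{L^2(\Omega)}\asymp\br\ell^{-1/4}\|h\|_*,\qquad
\max_\Omega|h|\lesssim\br\ell^{1/4}\|h\|_*,\label{eq:norms}\\
h(\xi_0)=(2\ell+1)\int_\Omega h(\xi)\,(\bar\xi\cdot\xi_0/2)^\ell\,d\xi .
\label{eq:repr}
\end{gather}

Let $\psi$ solve \eqref{eq:main} with $u=\delta n$, and put
$\varphi_k=\delta^{-k}\psi_k$. Then
\[
i\dot\varphi_k=\lambda_k\varphi_k+f\varphi_{k-1}+\delta^2D\varphi_{k+1}.
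\]
We remove the term $f\varphi_{k-1}$ by the change of variables
\begin{equation}\label{eq:c}
c_\ell=(2\ell+1)\sum_{k\le\ell}\frac{(\ell+k)!}{(\ell-k)!}f^{\ell-k}\varphi_k,
\qquad
\varphi_j=\sum_{k\le j}\frac{(-f)^{j-k}}{(j-k)!\,(j+k+1)!}\,c_k .
\end{equation}
The two formulas are inverse to each other. Indeed, for $\ell>k$ the
coefficient of $c_k$ in their composition is a difference of order $\ell-k$
of $j\mapsto(\ell+j)!/(j+k+1)!$, a polynomial of degree $\ell-k-1$.

Three consequences of \eqref{eq:c} will be used. First, $c=[\psi]$ when
$n=0$. Second, for a fixed field $u$, the quantity $\delta^\ell c_\ell$ does
not depend on $\delta$. Third, $\psi$ has finite type if and only if
$\|c_\ell\|_*$ grows at most exponentially, as one sees by bounding binomial
coefficients by powers of $2$.

\begin{lemma}\label{lem:c}
Let $\Lambda=\operatorname{diag}(\lambda_\ell)$. Componentwise,
\eqref{eq:main} is equivalent to
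\begin{equation}\label{eq:ceq}
\dot c=(-i\Lambda+\dot fS+B)\,c .
\end{equation}
Here $S_{\ell k}=(2\ell+1)(-f)^{\ell-1-k}$ for $k<\ell$, and $S_{\ell k}=0$
otherwise. Moreover, $B_{\ell k}=0$ for $k>\ell+1$, and
\[
B_{\ell,\ell+1}=\frac{-i\delta^2D}{(2\ell+2)(2\ell+3)},\qquad
B_{\ell k}=\delta^2f^{\ell-k}\Big(\zeta_{\ell k}\,n\cdot n
+\zeta'_{\ell k}\frac{M^2}{\br k^2}\Big)\quad(k\le\ell).
\]
The numbers $\zeta_{\ell k},\zeta'_{\ell k}$ are bounded, and they are
$O(1/\br\ell)$ for $k=\ell$.
\end{lemma}

\begin{proof}
The numbers $\varrho_{\ell k}=(\ell+k)!/(\ell-k)!$ satisfy
$\varrho_{\ell,k+1}=(\lambda_\ell-\lambda_k)\varrho_{\ell k}$. Hence the terms
$\lambda_k\varphi_k+f\varphi_{k-1}$ contribute $-i\lambda_\ell c_\ell$ to
$\dot c_\ell$. Differentiating the powers of $f$ contributes
$(2\ell+1)\dot fy_\ell$, where
$y_\ell=\sum_{k<\ell}(\ell-k)\varrho_{\ell k}f^{\ell-k-1}\varphi_k$. Since
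$(\ell+1-k)\varrho_{\ell+1,k}=(\ell+1+k)\varrho_{\ell k}$, we have
\begin{equation}\label{eq:y}
y_{\ell+1}=-fy_\ell+c_\ell,\qquad y_0=0 .
\end{equation}
Thus $(2\ell+1)y_\ell=(Sc)_\ell$. The terms containing $D$ give
\[
B_{\ell k}=-i\delta^2(2\ell+1)\sum_{j=\max(k-1,0)}^{\ell}
\frac{(-1)^{j+1-k}\,(\ell+j)!}{(\ell-j)!\,(j+1-k)!\,(j+k+2)!}\,
f^{\ell-j}Df^{j+1-k}.
\]
This yields the formula for $k=\ell+1$. For $k\le\ell$, \eqref{eq:Theta}
shows that $f^{\ell-j}Df^{j+1-k}=f^{\ell-k}\Theta(j)$ on $\HH_k$. If
$\ell-k\in\{0,1\}$, there are at most three terms. Their coefficients,
including the factor $2\ell+1$, are $O(\br\ell^{\ell-k-1})$, as required.

Let $\ell\ge k+2$. Since $\Theta(-1)=0$ on $\HH_0$, the sum may start at
$j=k-1$ in all cases. Up to sign and the factor $f^{\ell-k}$, it is the sum of
the residues at the integers of
\[
\Theta(z)\,\frac{(z+k+3)(z+k+4)\cdots(z+\ell)}{\prod_{j=k-1}^{\ell}(z-j)} .
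\]
This rational function is $O(z^{-4})$ at infinity, so it suffices to compute
its residues at $-1/2$ and $-3/2$. At these points the fraction has modulus
\[
\big|(\ell+\tfrac12)(k-\tfrac12)(k+\tfrac12)(k+\tfrac32)\big|^{-1}
\quad\text{and}\quad
\big|(k+\tfrac12)(\ell-\tfrac12)(\ell+\tfrac12)(\ell+\tfrac32)\big|^{-1},
\]
respectively. Both are $O(\ell^{-1}\br k^{-3})$, and the residues of $\Theta$
are $\pm(n\cdot n/4-M^2)/4$.
\end{proof}

A componentwise solution of \eqref{eq:ceq} which grows at most exponentially
in $\ell$, uniformly in $t$, gives through \eqref{eq:c} a solution of
\eqref{eq:main} in $\HH$. Such solutions are therefore determined by their
initial data. To prove a bound, it is enough to construct one solution which
satisfies it.

Next we diagonalize $-i\Lambda+\dot fS$ at each fixed time. Put
\[
\kappa_{jk}=\frac{2j+1}{\lambda_j-\lambda_k},\qquad\text{so that}\quad
|\kappa_{jk}|\le\frac{2}{|j-k|}.
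\]
Let $V$ and $W$ be lower triangular, with the identity on the diagonal and,
for $k<\ell$,
\begin{equation}\label{eq:VW}
V_{\ell k}=-i\kappa_{\ell k}\dot f\prod_{k<j<\ell}(-f-i\kappa_{jk}\dot f),
\qquad
W_{\ell k}=i\kappa_{\ell k}\dot f\prod_{k<j<\ell}(-f-i\kappa_{j\ell}\dot f).
\end{equation}
The equation $(-i\Lambda+\dot fS)c=-i\lambda_kc$ reads
$c_\ell=-i\kappa_{\ell k}\dot fy_\ell$ for $\ell>k$. By \eqref{eq:y} it is
solved by the $k$th column of $V$, and
\begin{equation}\label{eq:SV}
(SV)_{\ell k}=(2\ell+1)\prod_{k<j<\ell}(-f-i\kappa_{jk}\dot f),\qquad k<\ell .
\end{equation}
The transposed recursion shows that the $\ell$th row of $W$ is a left
eigenvector with eigenvalue $-i\lambda_\ell$. So $WV$ commutes with $\Lambda$,
whence $WV=I$. In the variable $b=Wc$ the equation becomes
\begin{equation}\label{eq:beq}
\dot b=(-i\Lambda+K)\,b,\qquad K=\dot WV+WBV .
\end{equation}
Each row of these matrices has finitely many nonzero entries. At both ends of
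a pulse, $b=c=[\psi]$.

\subsection{Fields of amplitude less than $\delta$}

\begin{proposition}\label{prop:sub}
Let $n\in C^2([0,T],\CC^3)$ satisfy $|n|_*\le\rho_0<1$, and let $s\in\RR$.
The propagators of \eqref{eq:ceq}, forward and backward in time, are bounded
on $\XX_s$. The bound depends only on $s,\rho_0,\delta,T$ and a bound for
$\|n\|_{C^2}$.
\end{proposition}

\begin{proof}
The products in \eqref{eq:VW} have norm at most
$\prod_{1\le j<\ell-k}(\rho_0+2|\dot n|_*/j)$. Together with
Lemma~\ref{lem:c}, this shows that the entries of $V$, $W$, $\dot W$ and $B$
are $O(\rho_1^{|\ell-k|})$ for any $\rho_1\in(\rho_0,1)$. These matrices, and
hence $K$, are bounded on $\XX_s$. Since $e^{-it\Lambda}$ is a strongly
continuous group of isometries of $\XX_s$, Duhamel's formula and Gronwall's
lemma apply to \eqref{eq:beq}.
\end{proof}

\begin{proposition}
Property \hyp2 holds.
\end{proposition}

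\begin{proof}
Choose $\chi\in C_c^\infty(0,2\pi)$ with $\sum_{m\in\ZZ}\chi(t+m\pi)=1$. For
$1\le k<L$, $\alpha\in\{0,\pi/2\}$ and a coordinate vector $v$, consider the
pulse $w(t)=\chi(t)\cos(2kt+\alpha)v$. Since
$\lambda_\ell-\lambda_{\ell-1}=2\ell$, the derivative of
$z\mapsto\Upsilon^{zw}$ at $0$ is
\[
Z=-\frac{i\pi\delta}{2}\big(e^{-i\alpha}\Pi_k(v\cdot x)\Pi_{k-1}
+e^{i\alpha}\Pi_{k-1}(v\cdot x)\Pi_k\big),
\]
where $\Pi_k$ is the projection onto $\HH_k$. By Proposition~\ref{prop:sub}
and Cauchy's inequality, $\Upsilon^{zw}=I+zZ+O(z^2)$ in the operator norm of
$\XX_s$. Therefore $(\Upsilon^{tw/m})^{\pm m}\to e^{\pm tZ}$ in that norm as
$m\to\infty$, locally uniformly in $t\in\RR$. The corresponding concatenated
pulses tend to zero in $C^1$, and their propagators and inverses preserve
$\XX_\infty$ by Proposition~\ref{prop:sub}.

It remains to write $U(q)$ as a fixed finite product of exponentials $e^{tZ}$
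with times continuous in $q$. We use the following result of
\cite[Section~3]{BCS14} (see also \cite{BCS12}): for each $k$, the six
operators $Z$ generate the Lie algebra $\mathfrak{su}(\HH_{k-1}\oplus\HH_k)$.
Consecutive blocks overlap, so all the $Z$ together generate
$\mathfrak{su}(P_L\HH)$. This algebra therefore has a basis of the form
$U_jZ_jU_j^{-1}$, with each $U_j$ a product of exponentials $e^{tZ}$. The map
$(t_j)\mapsto\prod_jU_je^{t_jZ_j}U_j^{-1}$ parametrizes a neighbourhood of the
identity. Finally, $U(\cdot)$ is homotopic to the constant map $I$. By
subdividing the homotopy, we write it as a finite product of continuous maps
with values in that neighbourhood.
\end{proof}

\subsection{Slow fields of amplitude up to $\delta$}

When $|n|$ reaches $1$, the geometric decay used above disappears. For slowly
varying pulses, the growth of the spectral gaps replaces it.

\begin{proposition}\label{prop:slow}
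Let $n$ be a complex pulse with $|n|_*\le1$ and $|\dot n|_*\le\eps$. The
following statements hold uniformly when $T$, $\delta$ and $\|n\|_{C^5}$ stay
bounded.
\begin{itemize}
\item[(a)] Equation \eqref{eq:beq} is well posed in $\XX_{3/2}$, forward and
backward in time.
\item[(b)] For the initial state $\phi^\mu$, we have
$\|b_k\|_*\lesssim k^{-2+}$ and $\|\dot b_k\|_*\lesssim k^{-1+}$.
\item[(c)] For this solution and every complex pulse $w$ of duration $T$,
\[
dF^\mu_\ell(n)[w]=\int_0^Te^{i\lambda_\ell t}(\dot w\cdot\xi)\,(WSVb)_\ell\,dt
+O\big(\ell^{0+}\|\dot w\|_{L^1}+\ell^{2+}\|w\|_{L^1}\big)
\]
in the norm $\|\cdot\|_*$.
\end{itemize}
In particular, \hyp1 holds.
\end{proposition}

\begin{proof}
Write $d=\br{\ell-k}$. By \eqref{eq:VW}, Lemma~\ref{lem:c} and Leibniz' rule,
for $j\le4$,
\[
\|\partial_t^jV_{\ell k}\|_*+\|\partial_t^jW_{\ell k}\|_*\lesssim d^{j-1+2\eps},
\qquad\|\partial_t^jB_{\ell k}\|_*\lesssim d^j .
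\]
Hence $\|\partial_t^jK_{\ell k}\|_*\lesssim\ell^{0+}d^j$ for $j\le3$. On the
diagonal,
\[
K_{\ell\ell}=B_{\ell\ell}+W_{\ell,\ell-1}B_{\ell-1,\ell}
+B_{\ell,\ell+1}V_{\ell+1,\ell}=O(1/\br\ell).
\]

Fix a large integer $\ell_1$. Starting from $R^0=K$, define for $p=0,1,2$
\[
X^p_{\ell k}=\frac{iR^p_{\ell k}}{\lambda_\ell-\lambda_k}
\quad(\ell\ge\ell_1,\ k\ne\ell),\qquad R^{p+1}=\dot X^p+X^pK,
\]
the other entries of $X^p$ being zero. We have
$|\lambda_\ell-\lambda_k|\ge\br\ell d/2$ for $k\ne\ell$. By induction, for
$j\le3-p$ and uniformly in $\ell_1$,
\[
\|\partial_t^jR^p_{\ell k}\|_*\lesssim\ell^{-p+}d^j,\qquad
\|\partial_t^jX^p_{\ell k}\|_*\lesssim\ell^{-p-1+}d^{j-1}.
\]
All these entries vanish for $k>\ell+4$. Put $X=X^0+X^1+X^2$ and
$\tilde b=(I+X)b$. Then
\begin{equation}\label{eq:nf}
\dot{\tilde b}=-i\Lambda\tilde b+Rb,\qquad
R=R^3+\sum_{p=0}^2\big(R^p+i[\Lambda,X^p]\big).
\end{equation}
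The last sum is diagonal in the rows $\ell\ge\ell_1$. So, for a numerical
multiple $\eps_1$ of $\eps$,
\begin{equation}\label{eq:nfb}
d\,\|X_{\ell k}\|_*+\|\dot X_{\ell k}\|_*+\|R_{\ell\ell}\|_*
\lesssim\br\ell^{\eps_1-1},\qquad
\|R_{\ell k}\|_*\lesssim\br\ell^{\eps_1-3}\quad(k\ne\ell),
\end{equation}
where only the last constant depends on $\ell_1$.

For $-6\le s\le2-2\eps_1$ we have
\[
\sum_{k\le\ell+4}\frac{\br k^{-s}}{\br{\ell-k}}
\lesssim(\br\ell^{-s}+\br\ell^{-1})\log(2+\ell).
\]
We can thus choose $\ell_1$ so that $X$ has norm at most $1/2$ on all these
spaces $\XX_s$. The operator $R$ is bounded on them. Consequently
\eqref{eq:nf}, with $b=(I+X)^{-1}\tilde b$, is well posed in $\XX_s$ for
$-3\le s\le2-2\eps_1$. The time derivatives of its solutions lie in
$\XX_{-6}$, where $I+X$ is still invertible, so $b$ solves \eqref{eq:beq}.
This proves (a).

For (b), take $s=2-2\eps_1$, which gives the bound on $b$. By \eqref{eq:nfb},
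$\|(Rb)_k\|_*\lesssim k^{-3+}$. The sequence $\tilde b(0)=[\phi^\mu]$ is
finitely supported, so \eqref{eq:nf} gives $\|\tilde b_k\|_*\lesssim k^{-3+}$
and $\|\dot{\tilde b}_k\|_*\lesssim k^{-1+}$. The identity
$(I+X)\dot b=\dot{\tilde b}-\dot Xb$ then gives the bound on $\dot b$. To
obtain \hyp1, apply (b) with $(\rho(n)\delta,\,n/\rho(n))$ in place of
$(\delta,n)$.

For (c), let a prime denote differentiation with respect to $n$ in the
direction $w$. The sequence $c'$ grows at most exponentially, by Cauchy's
inequality and Proposition~\ref{prop:sub} applied with $2\delta$. It solves
\eqref{eq:ceq} with zero initial datum and the source $h^1+h^2$, where
\[
h^1=(\dot w\cdot\xi)Sc,\qquad h^2=(\dot fS'+B')c .
\]
From $c=Vb$ we get $\|c_k\|_*\lesssim k^{-1+}$. Hence
\[
\|(Wh^1)_k\|_*\lesssim k^{1+}|\dot w|,\qquad
\|(Wh^2)_k\|_*\lesssim k^{2+}|w| .
\]
Duhamel's formula, applied to each source in its own space $\XX_s$, gives
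\[
\|(Wc')_k\|_*\lesssim k^{1+}\|\dot w\|_{L^1}+k^{2+}\|w\|_{L^1}.
\]
By \eqref{eq:nf},
\[
c'_\ell(T)=\int_0^Te^{i\lambda_\ell t}
\big(RWc'+(I+X)W(h^1+h^2)\big)_\ell\,dt .
\]
The term $Wh^1$ is the main term in (c). By \eqref{eq:nfb}, all the others are
within the stated error.
\end{proof}

We also need the kernel in (c) pointwise. Where $f\ne0$, formulas
\eqref{eq:VW} and \eqref{eq:SV} give, for $k<\ell$,
\begin{equation}\label{eq:WSV}
(WSV)_{\ell k}=(2\ell+1)(-f)^{\ell-1-k}\,\Xi_{\ell k}\big(\dot f/(if)\big),
\end{equation}
where
\[
\Xi_{\ell k}(\alpha)=g_{\ell k}+\sum_{k<j<\ell}\alpha|\kappa_{j\ell}|\,g_{jk}
\prod_{j<m<\ell}(1+\alpha|\kappa_{m\ell}|),\qquad
g_{jk}=\prod_{k<m<j}(1-\alpha\kappa_{mk}).
\]
For complex $|\alpha|\le2\eps$, the polynomial $\Xi_{\ell k}$ and its
derivative are $O(\ell^{0+})$. For $0<\alpha\le\eps$ all the terms are
positive. Since $\kappa_{mk}\ge\kappa_{m0}$, we then have
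$g_{jk}\le g_{j0}/g_{k+1,0}$. Also
$g_{k+1,0}\ge\prod_{m=1}^k(1-2\eps/m)\ge\br k^{-5\eps}$. Therefore
\begin{equation}\label{eq:Xi}
\Xi_{\ell0}(\alpha)\ge\br\ell^{-5\eps},\qquad
0<\Xi_{\ell k}(\alpha)\le\br k^{5\eps}\,\Xi_{\ell0}(\alpha)
\qquad(0<\alpha\le\eps).
\end{equation}

\subsection{The reference pulse}

Let $\xi_0=e_1+ie_2\in\Omega$ and $e_3=e_1\times e_2$. We say that a pulse $n$
\emph{crosses $\xi_0$ at time $t_0$} if $|n|=1$ near $t_0$ and
\begin{equation}\label{eq:cross}
n(t_0)=e_1,\qquad\dot n(t_0)=\alpha_2e_2+\alpha_3e_3,\qquad
\alpha_2,\alpha_3>\eps/10 .
\end{equation}
Given an initial frame, let $b^\nu$ be the solution of \eqref{eq:beq} starting
from its $\nu$th state. The next lemma provides crossings at which the
component $b^\mu_0$ dominates all the others.

\begin{lemma}\label{lem:ref}
There are a smooth pulse $\gamma$, with $|\gamma|\le1$ and
$|\dot\gamma|\le\eps/4$, and $\eta_0,\eta_1>0$ with the following property.
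Let $\|\theta\|_{C^5}\le\eta_0$, $\mu\in\{1,\dots,r\}$ and $\xi_0\in\Omega$.
After multiplying $\xi_0$ by a suitable complex number of modulus one,
$n_\theta$ crosses $\xi_0$ at a time $t_0$ at which, for the initial frame
$\Phi$,
\begin{equation}\label{eq:dom}
|b^\mu_0(t_0)|-\sum_{(\nu,k)\ne(\mu,0)}\br k^{5\eps}\,|b^\nu_k(t_0,\xi_0)|
>\eta_1 .
\end{equation}
\end{lemma}

\begin{proof}
Fix first $\mu$ and $\xi_0$. Choose a smooth pulse $\Gamma$, with
$|\Gamma|\le1$ and $|\dot\Gamma|\le\eps/4$, which crosses $\xi_0$ at some time
$t_0$ with $\alpha_2=\alpha_3=\eps/8$. At time $t_0$, finitely supported
sequences $b$ correspond injectively to states, through $c=Vb$ and
\eqref{eq:c}. Those with $b_k(\xi_0)=0$ for all $k$ form an
infinite-dimensional space. So we can choose a frame at time $t_0$ such that
$b^\mu$ is supported at $k=0$ and the other $b^\nu$ lie in that space. The
left-hand side of \eqref{eq:dom} is then positive. By
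Proposition~\ref{prop:slow}(a), this frame comes from an initial frame in
$\XX_{3/2}$.

These conditions are stable. By \eqref{eq:norms}, the left-hand side of
\eqref{eq:dom} is continuous on $\XX_{3/2}^r\times\Omega$. For $\xi$ near
$\xi_0$, the function $\Gamma(t)\cdot\hat\xi$ has a simple zero near $t_0$. At
that time $\Gamma$ crosses a multiple of $\xi$ close to $\xi_0$. Thus $\Gamma$
works, with a uniform margin, for a neighbourhood of $\xi_0$ and an
$\XX_{3/2}$-neighbourhood of the initial frame. By compactness, finitely many
such pulses cover $\{1,\dots,r\}\times\Omega$.

We concatenate these pulses. Before each of them we insert a small pulse which
brings the current frame into the required neighbourhood. To see that this is
possible, let $\Psi,\Psi'$ be frames in $\XX_{3/2}$. For large $L$ choose
$U\in SU(P_L\HH)$ with $U\pol(P_L\Psi)=\pol(P_L\Psi')$. Then
\[
U\Psi=\pol(P_L\Psi')\,(\Psi^*P_L\Psi)^{1/2}+(I-P_L)\Psi\longrightarrow\Psi'
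\]
in $\XX_{3/2}$ as $L\to\infty$, and \hyp2 approximates $U$. The current frame
stays in $\XX_{3/2}$ by Propositions~\ref{prop:sub} and~\ref{prop:slow}(a).
This defines $\gamma$.

Finally, $|n_\theta|=|\gamma|$, so the crossings persist for small $\theta$.
Each $b^\nu_k$ depends continuously on $\theta$, uniformly in $t$. The tail of
the sum in \eqref{eq:dom} is uniformly small by
Proposition~\ref{prop:slow}(b). So \eqref{eq:dom} persists as well.
\end{proof}

\subsection{Response to a wave packet}

We show that a short oscillation of $\theta$ at a crossing produces, to
leading order, the reproducing kernel in \eqref{eq:repr}.

\begin{lemma}\label{lem:packet}
Let $\|\theta\|_{C^5}\le\eta_0$, with $\eta_0$ small, and let $n=n_\theta$
cross $\xi_0$ at $t_0$. For large $\ell$ there are $\vartheta\in E_\ell$ with
$\|\vartheta\|\lesssim1$ and $\zeta\in\CC$ with $|\zeta|\gtrsim\ell^{5/2}$
such that, for every $\nu$,
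\[
\big\|(A_\ell(\theta)\vartheta)^\nu
-\zeta\,a^\nu\,(\xi\cdot\bar\xi_0/2)^\ell\big\|_{L^1(\Omega)}
\lesssim\ell^{5/4+},
\]
where
\[
a^\nu=\sum_{k\le\ell^{1-6\eps}}(-1)^k\,\Xi_{\ell k}(\alpha_2)\,
b^\nu_k(t_0,\xi_0).
\]
The constants are uniform in $\theta$, $t_0$ and $\xi_0$.
\end{lemma}

\begin{proof}
We measure time from $t_0$, which changes only a constant phase, and we drop
the index $\nu$ from $b$.

\emph{Coordinates.} For $z\in\CC/2\pi\ZZ$, with $y=\Im z$, let
\[
\xi(z)=e_1+i(\cos z\,e_2+\sin z\,e_3).
\]
Up to phases, the points $\xi(z)/\cosh y$ cover almost all of $\Omega$. On
phase-invariant functions the measure is $d\Re z\,dy/(4\pi\cosh^2y)$. For
$f=n(t)\cdot\xi(z)$, with $|y|\le1$ and $t$ small,
\[
\log f=i\alpha(z)t-q(z)t^2+O(t^3),
\]
where
\begin{align*}
\alpha(z)&=\alpha_2\cos z+\alpha_3\sin z,\\
2q(z)&=\alpha_2^2+\alpha_3^2-\alpha(z)^2
-i\,\ddot n(0)\cdot(\cos z\,e_2+\sin z\,e_3).
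\end{align*}
The function $Q(z)=q(z)+\overline{q(0)}$ satisfies $Q(0)=\alpha_3^2$, and
$\Re Q\ge\alpha_3^2/4$ for small $|y|$. The zeros of $\alpha(z)-\alpha_2$ are
$0$ and $z_1=2\arctan(\alpha_3/\alpha_2)$. By \eqref{eq:cross}, they are
uniformly simple and $\sin z_1\gtrsim1$.

\emph{The packet.} Put
\[
\beta(t)=\exp\big(-i\ell\alpha_2t-\ell\,\overline{q(0)}\,t^2\big),
\qquad|\beta(t)|=e^{-\ell\alpha_3^2t^2/2}.
\]
A variation $e^{-i\lambda_\ell t}\beta(t)v$ of $\theta$ gives a variation
$w=e^{-i\lambda_\ell t}\beta(t)p(t)$ of $n$. As $v$ ranges over $\RR^3$, the
vector $p(0)$ ranges over $e_1^\perp$. We choose a bounded $v$ with
$p(0)=-\sin z_1\,e_2+\cos z_1\,e_3$, so that
\begin{equation}\label{eq:polar}
p(0)\cdot\xi(z)=i\sin(z-z_1).
\end{equation}
The Fourier transform of the packet is a Gaussian of width $O(\sqrt\ell)$
centred at $\lambda_\ell+\ell\alpha_2$. We periodize the packet, project it
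onto $E_\ell$, and call the result $\vartheta$. On the support of $\gamma$
this changes it by $O(\ell^{-\infty})$ in $C^5$, which is negligible by
\eqref{eq:cauchy}.

We have $\|w\|_{L^1}\lesssim\ell^{-1/2}$,
$\|\dot w+i\lambda_\ell w\|_{L^1}\lesssim\ell^{1/2}$ and
$\|(WSV)_{\ell k}\|_*\lesssim\ell^{1+}$. By Proposition~\ref{prop:slow}(b)
and (c),
\begin{equation}\label{eq:resp}
(A_\ell(\theta)\vartheta)^\nu=-i\lambda_\ell\int\beta\,(p\cdot\xi)
\sum_{k\le\ell^{1-6\eps}}(WSV)_{\ell k}\,b_k\,dt+O(\ell^{3/2+})
\end{equation}
in the norm $\|\cdot\|_*$. By \eqref{eq:norms}, the error is $O(\ell^{5/4+})$
in $L^1(\Omega)$.

\emph{Localization.} We have $\beta=O(\ell^{-\infty})$ for
$|t|\ge\ell^{-1/2+\eps}$. For the other times, consider a point of $\Omega$
with $|y|\ge\ell^{-1/2+2\eps}$. There $|e_1\cdot\hat\xi|=\tanh|y|$, so
\eqref{eq:modf} gives $|n(t)\cdot\xi|^2\le1-\ell^{-1+4\eps}/4$. On $\Omega$,
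formulas \eqref{eq:VW} and \eqref{eq:SV} give
\[
|(WSV)_{\ell k}|\lesssim\ell^2\max\{|n\cdot\xi|,1/2\}^{\ell-k}.
\]
Up to $O(\ell^{-\infty})$, we may therefore restrict \eqref{eq:resp} to
\[
|y|\le\ell^{-1/2+2\eps},\qquad|t|\le\ell^{-1/2+3\eps}.
\]
By \eqref{eq:WSV}, the main term of \eqref{eq:resp} at $\xi(z)/\cosh y$ is
then $\pm i\lambda_\ell(2\ell+1)\mathcal J(z)/\cosh^\ell y$, with
\begin{align*}
\mathcal J(z)&=\int e^{i\ell(\alpha(z)-\alpha_2)t-\ell Q(z)t^2}\,a(t,z)\,dt,\\
a(t,z)&=(p\cdot\xi(z))\,f^{\ell-1}e^{-i\ell\alpha(z)t+\ell q(z)t^2}
\sum_{k\le\ell^{1-6\eps}}\Xi_{\ell k}\Big(\frac{\dot f}{if}\Big)
\frac{b_k(t,\xi(z))}{(-f)^k}.
\end{align*}
We must compute $\mathcal J/\cosh^\ell y$ up to $O(\ell^{-7/4+})$ in $L^1$.

\emph{Freezing the amplitude.} In the region considered, $|f|^{-k}$ and
$\cosh^ky$ are bounded for $k\le\ell^{1-6\eps}$. We use
Proposition~\ref{prop:slow}(b), \eqref{eq:norms}, and Cauchy's inequality in
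$z$ on discs of radius $1/\br k$. They give
\[
|b_k(t,\xi(z))|\lesssim k^{-7/4+},\qquad
|\partial_tb_k(t,\xi(z))|+|\partial_zb_k(t,\xi(z))|\lesssim k^{-3/4+}.
\]
The factor $f^\ell e^{-i\ell\alpha t+\ell qt^2}$ is $\exp O(\ell t^3)$, and
its time derivative is $O(\ell t^2)$. Hence the sum in $a$ is $O(\ell^{0+})$,
and
\begin{equation}\label{eq:lip}
|\partial_ta(t,z)|+|\partial_za(0,z)|\lesssim\ell^{1/4+}.
\end{equation}
The exponential in $\mathcal J$ has modulus
$\lesssim|\beta f^\ell|\le|\beta|\cosh^\ell y$. We estimate the contribution
of $a(t,z)-a(0,z)$ in two ways: directly, and after integrating
$e^{i\ell(\alpha(z)-\alpha_2)t}$ by parts once. The boundary terms are
negligible because of $\beta$. The contribution to $\mathcal J/\cosh^\ell y$
is thus
\[
\lesssim\frac{\ell^{-3/4+}}{1+\sqrt\ell\,|\alpha(z)-\alpha_2|}.
\]
The integral of this bound over $|y|\le\ell^{-1/2+2\eps}$ is
$O(\ell^{-7/4+})$.

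\emph{The Gaussian integral.} Up to $O(\ell^{-\infty})$, what remains of
$\mathcal J$ is
\[
a(0,z)\,\sqrt{\frac{\pi}{\ell Q(z)}}\,
\exp\Big(-\frac{\ell(\alpha(z)-\alpha_2)^2}{4Q(z)}\Big).
\]
The factor multiplying $a(0,z)$ is $O(\ell^{-1/2}\cosh^\ell y)$. It is
$O(\ell^{-\infty})$ unless $z$ lies within $\ell^{-1/2+3\eps}$ of $0$ or
$z_1$, and these two regions have area $O(\ell^{-1+})$. Near $z_1$,
\eqref{eq:polar} gives $a(0,z)=O(\ell^{-1/2+})$, so this region contributes
$O(\ell^{-2+})$ in $L^1$. Near $0$, \eqref{eq:lip} gives
$a(0,z)=-i\sin z_1\,a^\nu+O(\ell^{-1/4+})$, and the other factor equals
\[
\frac{\sqrt\pi}{\alpha_3\sqrt\ell}\,\cos^{2\ell}(z/2)\,
\big(1+O(\ell^{-1/2+})\big).
\]
Finally, $\cos^2(z/2)=\xi(z)\cdot\bar\xi_0/2$, and on $\Omega$ the function
$(\xi\cdot\bar\xi_0/2)^\ell$ is $O(\ell^{-\infty})$ outside this region. The
lemma follows, with
$|\zeta|=\lambda_\ell(2\ell+1)\sqrt{\pi/\ell}\,\sin z_1/\alpha_3$.
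\end{proof}

\subsection{Controllability result}

\begin{proposition}
Property \hyp3 holds for the pulse $\gamma$ of Lemma~\ref{lem:ref}.
\end{proposition}

\begin{proof}
Let $h\in\HH_\ell^r$ satisfy $\max_\nu\max_\Omega|h^\nu|=1$, and choose $\mu$
and $\xi_0$ with $|h^\mu(\xi_0)|=1$. This equality does not depend on the
phase of $\xi_0$. Take the crossing given by Lemma~\ref{lem:ref}. By
\eqref{eq:Xi} and \eqref{eq:dom},
\[
|a^\mu|-\sum_{\nu\ne\mu}|a^\nu|\ge\eta_1\br\ell^{-5\eps}.
\]
Lemma~\ref{lem:packet} and \eqref{eq:repr} now give, for large $\ell$,
\[
\Big|\sum_\nu\int_\Omega\overline{h^\nu}\,(A_\ell(\theta)\vartheta)^\nu\,d\xi\Big|
\ge\frac{|\zeta|\,\eta_1\br\ell^{-5\eps}}{2\ell+1}-O(\ell^{5/4+})\ge\ell .
\]
Here $\|\vartheta\|\lesssim1$ and $\|h\|_{L^2(\Omega)}\le\sqrt r$. So, for the
norm of $L^2(\Omega)$ on $\HH_\ell^r$, the adjoint of $A_\ell(\theta)$ is
bounded below by a constant times $\ell$. Hence $A_\ell(\theta)$ has a right
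inverse of norm $O(1/\ell)$. By \eqref{eq:norms}, the same is true for the
norm $\|\cdot\|_*$.
\end{proof}

Thus the conclusion of Theorem~\ref{thm:crit} holds for every $\delta>0$ and
every $r$.

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
Choose $\delta'<\delta$ larger than the types of the $2r$ given states, and
work with $\delta'$ in place of $\delta$. Denote the two frames by $\Psi^0$
and $\Psi^1$. Complex conjugation preserves the type. By \eqref{eq:typeX} and
Theorem~\ref{thm:crit}, there are smooth compactly supported fields of
amplitude at most $\delta'$ which steer $\Phi$ to $\overline{\Psi^0}$ and to
$\Psi^1$.

If $\psi(t)$ solves \eqref{eq:main} with the field $u(t)$, then
$\overline{\psi(T-t)}$ solves it with the field $u(T-t)$. Since $\Phi$ is
real, the time reversal of the first field steers $\Psi^0$ to $\Phi$. We
follow it by the second field.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reach}]
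The case $r=1$ of Theorem~\ref{thm:sim} shows that (ii) implies (i). Assume
(i), and choose $\delta'<\delta$ larger than both $\max|u|$ and
$\type(\psi^0)$. By \eqref{eq:typeX} and Proposition~\ref{prop:sub}, applied
with $\delta'$, we get $\psi^1\in\XX_0$. Hence
$\type(\psi^1)\le\delta'<\delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Part (a) and the sufficiency in (b) follow from Theorem~\ref{thm:reach}. For
the necessity in (b), consider a closed interval on which $u$ is $C^2$, and
suppose that the state has finite type at its left end. At that time
$\delta^\ell c_\ell$ grows at most exponentially and does not depend on
$\delta$. So, for $\delta$ large, $c\in\XX_0$ initially and $|n|\le1/2$ on the
interval. By Proposition~\ref{prop:sub}, $c\in\XX_0$ at the right end, where
the state therefore has finite type. We conclude by induction on the number of
intervals.
\end{proof}

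\end{document}
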